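\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[british]{babel}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\DeclareMathOperator{\Exp}{\mathbb{E}}
\renewcommand{\Pr}{{\mathbb P}}
\DeclareMathOperator{\conv}{Conv}
\DeclareMathOperator{\diam}{diam}
\newcommand{\be}{{\mathbf e}}
\newcommand{\re}{{\mathrm e}}
\newcommand{\ud}{{\mathrm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\calF}{{\mathcal F}}
\newcommand{\calS}{{\mathcal S}}
\newcommand{\hp}{\tfrac{\pi}{2}}

\begin{document}

\title{Ballisticity of the planar random walk\\ avoiding its convex hull}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

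\begin{abstract}
Let $X_0,X_1,\ldots$ be the random walk in $\R^2$ whose steps are uniform on the unit circle, or on the unit disc, subject to not entering the convex hull of the whole of its earlier trajectory. This is the rancher process of Angel, Benjamini and Vir\'ag, who conjectured that it has a limiting speed and a limiting direction. We prove both conjectures, with a polynomial rate: almost surely $X_n=vn\ell+O(n^{1-\gamma})$, where $v$ and $\gamma$ are positive constants and $\ell$ is a uniform random unit vector. We also prove the planar case of a conjecture of Comets, Menshikov and Wade, that the speed of the walk with memory $k$ tends to $v$ as $k\to\infty$. The proofs rest on a monotonicity property which the walk acquires when it is run in continuous time.
\end{abstract}

\medskip
\noindent
{\em Key words:} Random walk; convex hull; rancher; ballistic; limiting direction; monotone coupling.

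\medskip
\noindent
{\em AMS Subject Classification:} 60K35 (Primary) 60F15, 60G50, 52A22 (Secondary).

\section{Introduction and main results}

For a random walk that interacts with its own past, even the law of large numbers can be hard to come by. Where it is known, the proof often finds times at which the walk forgets its history, as for the excited random walk~\cite{BW03,BR07}, or reduces the history to a summary statistic, as for walks repelled by their centre of mass~\cite{CMVW}; see~\cite{Pem} for a survey of related models. Nor does escape at a linear rate guarantee an asymptotic direction: the kinetic prudent walk~\cite{BFV10} moves at positive speed, but its scaling limit is not a straight line.

This paper concerns the \emph{rancher process} of Angel, Benjamini and Vir\'ag~\cite{ABV03}, which may not enter the convex hull of its past. The hull is unboundedly complicated, and a vertex created at any earlier time may influence the next step, so neither approach applies directly.

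To define the process, fix a probability measure $\mu$ on $(0,1]$ and set $X_0=0$. Given $X_0,\ldots,X_n$, the step $X_{n+1}-X_n$ has length drawn from $\mu$ and an independent direction, uniform among those for which the segment from $X_n$ to $X_{n+1}$ meets $\conv\{X_0,\ldots,X_n\}$ only at $X_n$. Steps of length one give the model of~\cite{ABV03}. The choice $\mu(\ud\lambda)=2\lambda\,\ud\lambda$ gives steps that are uniform on the permitted sector of the unit disc, which is the infinite-memory model of Comets, Menshikov and Wade~\cite{CMW}.

For steps of length one, it was proved in~\cite{ABV03} that $\limsup_{n\to\infty}\|X_n\|/n>0$ a.s., and Zerner~\cite{Zerner} replaced the $\limsup$ by a $\liminf$. Angel, Benjamini and Vir\'ag conjectured that $\|X_n\|/n$ converges to a constant, which their simulations put at about $0.314$, and that $X_n/\|X_n\|$ converges. Comets, Menshikov and Wade proved the corresponding statements, in every dimension, for a walk that remembers only the origin and its last $k$ steps. As far as we know, both conjectures have remained open for the rancher itself. Our main result settles them.

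\begin{theorem}
\label{thm:main}
There are constants $v>0$ and $\gamma>0$, depending only on $\mu$, and a random vector $\ell$, uniform on the unit circle, such that
\[ X_n=vn\ell+O(n^{1-\gamma})\quad\text{as } n\to\infty,\text{ a.s.} \]
In particular, $\|X_n\|/n\to v$ and $X_n/\|X_n\|\to\ell$ a.s., and $\Exp\|X_n\|/n\to v$.
\end{theorem}

The speed $v$ is identified in~\eqref{eq:v} below, in terms of a translation-invariant version of the walk. Theorem~\ref{thm:main} also bounds the \emph{width} of the path, that is, the largest distance from $X_0,\ldots,X_n$ to the line through $0$ and $X_n$: it is $O(n^{1-\gamma})$ a.s.

Our second result concerns the planar walk with memory $k$ of~\cite{CMW}, in which steps are uniform on the disc and the set to be avoided is $\conv\{0,X_{n-k},\ldots,X_n\}$. By~\cite[Theorem~1.1]{CMW}, that walk has a limiting speed $v_{2,k}$. The next theorem proves the planar case of~\cite[Conjecture~1.4]{CMW}.

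\begin{theorem}
\label{thm:memory}
Let $v_{2,\infty}$ be the speed in Theorem~\ref{thm:main} for $\mu(\ud\lambda)=2\lambda\,\ud\lambda$. There are constants $C<\infty$ and $\gamma>0$ such that $|v_{2,k}-v_{2,\infty}|\leq Ck^{-\gamma}$ for all $k\in\N$.
\end{theorem}

Several questions are not answered here. Our exponent $\gamma$ is small, and we do not prove the conjecture of~\cite{ABV03} that the width is $n^{3/4+o(1)}$. We do not show that $v_{2,k}$ is monotone in $k$. The method is also specific to the plane, because it orders the normal cones of the hull as intervals.

The new ingredient is the following. Propose steps at the times of a Poisson process, and reject those that point into the hull. If two hulls are driven by the same proposals, then in a suitable setting the outer normals at the two walkers remain ordered. This lets us bound the walk, each time that it touches one side of its hull, by a fresh walk started from the tip of an infinite wedge. The latter has no history and is symmetric about the axis of the wedge. An induction on the angle of the wedge then shows that the walk touches both sides of its hull frequently, and the limiting direction and speed follow from this.

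Some of the ideas are borrowed. Replacing the distant past by a ray, and exploiting a reflection symmetry at renewal times, come from~\cite{CMW}. A rejection-sampling description of the rancher appears in~\cite{Zerner}, where it is used for another purpose. Driving several processes by the same Poisson clocks in order to preserve an order is the basic coupling for attractive particle systems~\cite{Lig}.

The paper is arranged as follows. Section~\ref{sec:prelim} gives the continuous-time construction and a short proof that the hull grows linearly. The monotone coupling is in Section~\ref{sec:coupling}, and Section~\ref{sec:renewal} uses it to build a renewal structure and carry out the induction. We obtain the limiting direction in Section~\ref{sec:direction}, and complete the proof of Theorem~\ref{thm:main} in Section~\ref{sec:speed}. Theorem~\ref{thm:memory} is proved in Section~\ref{sec:memory}.

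\section{Preliminaries}
\label{sec:prelim}

Write $\be(u):=(\cos u,\sin u)$ for $u\in\R$, and let $m$ be the mean of $\mu$. The letters $c,C$ denote positive finite constants that depend only on $\mu$ and may change from line to line; constants with subscripts are fixed.

A \emph{state} is a triple $(x,K,I)$ consisting of a closed convex set $K\subseteq\R^2$ (the \emph{hull}), a point $x\in K$, and an interval $I=[\alpha,\beta]\subset\R$ of length at most $\pi$ (the \emph{arc}), such that the outer unit normals to $K$ at $x$ are exactly the vectors $\be(u)$, $u\in I$. Note that the arc consists of real numbers, not of angles modulo $2\pi$. A direction lies outside the tangent cone of $K$ at $x$ if and only if it has positive scalar product with some outer normal. So these directions are the $\be(\psi)$ with
\begin{equation}
\label{eq:accept}
\alpha-\hp<\psi<\beta+\hp .
\end{equation}

Let $\Pi$ be a Poisson process on $(0,\infty)\times\R\times(0,1]$ with intensity $\ud t\,\ud\psi\,\mu(\ud\lambda)$, and let $\calF_t$ be generated by the initial data and the atoms of $\Pi$ up to time $t$. A \emph{walk} is a right-continuous adapted process of states $(Z_t,K_t,I_t)$, with $I_t=[\alpha_t,\beta_t]$, that evolves as follows. An atom $(t,\psi,\lambda)$ is \emph{accepted} if~\eqref{eq:accept} holds for the arc $I_{t-}$. In that case $Z_t=Z_{t-}+\lambda\be(\psi)$, and the new hull satisfies
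\[ \{Z_{t-},Z_t\}\subseteq K_t\subseteq\overline{\conv}\,(K_{t-}\cup\{Z_t\}). \]
At all other times the state does not change. We say that the walk has \emph{memory} $k\in\N$ if its hull always contains its last $k+1$ positions (or all its positions, if there are fewer). It has \emph{full memory}, or memory $k=\infty$, if the second inclusion is always an equality.

We must still specify the new arc. Every outer normal at $Z_t$ has non-negative scalar product with $\be(\psi)$, because $Z_{t-}\in K_t$. Every outer normal at $Z_{t-}$ with this property is an outer normal at $Z_t$, and by~\eqref{eq:accept} one of them has positive scalar product with $\be(\psi)$. Hence the new normals form an arc of the circle, and we define $I_t$ to be its representative such that
\begin{equation}
\label{eq:update}
\emptyset\neq I_{t-}\cap[\psi-\hp,\psi+\hp]\ \subseteq\ I_t\ \subseteq\ [\psi-\hp,\psi+\hp].
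\end{equation}
In particular, consecutive arcs intersect. It also follows from~\eqref{eq:update} that
\begin{equation}
\label{eq:leave}
\begin{aligned}
\beta_{t-}\geq u>\beta_t\quad&\Longrightarrow\quad u\in I_{t-}\text{ and }\psi<u-\hp,\\
\alpha_{t-}\leq u<\alpha_t\quad&\Longrightarrow\quad u\in I_{t-}\text{ and }\psi>u+\hp.
\end{aligned}
\end{equation}

Let $N_t$ count the jumps up to time $t$. Integrating over~\eqref{eq:accept}, we see that
\begin{equation}
\label{eq:drift}
N\text{ has rate }\pi+\beta_t-\alpha_t\in[\pi,2\pi],\quad\text{and}\quad Z\text{ has drift } m\bigl(\be(\alpha_t)+\be(\beta_t)\bigr).
\end{equation}
Define the support function and the \emph{gap} in direction $u$ by
\[ h_t(u):=\sup_{y\in K_t}y\cdot\be(u),\qquad g_t(u):=h_t(u)-Z_t\cdot\be(u). \]
Thus $g_t(u)=0$ exactly when $\be(u)$ is an outer normal at time $t$. This must be so at the first time $r\geq s$ at which $Z_r\cdot\be(u)\geq h_s(u)$. Therefore
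\begin{equation}
\label{eq:gap}
g_r(u)>0\text{ for all }r\in[s,t]\quad\Longrightarrow\quad (Z_t-Z_s)\cdot\be(u)<g_s(u).
\end{equation}
In the same way, if $\sigma$ is a jump time with $g_{\sigma-}(u)=0$, then
\begin{equation}
\label{eq:gap2}
g_r(u)>0\text{ for all }r\in[\sigma,t]\quad\Longrightarrow\quad (Z_t-Z_{\sigma-})\cdot\be(u)<0\ \text{ and }\ g_\sigma(u)\leq1 .
\end{equation}

Two walks with full memory will be central. The \emph{rancher} starts from $Z_0=X_1$, with $K_0$ the segment from $0$ to $X_1$. Its successive positions have the law of $X_1,X_2,\ldots$, so we may take $Z_t=X_{1+N_t}$. By~\eqref{eq:update}, its arcs have positive length. For $\phi\in[0,\pi]$, the \emph{$\phi$-wedge walk} starts at the origin with arc $[\phi,\pi]$ and hull
\[ \{y\in\R^2: y\cdot\be(u)\leq0\text{ for all }u\in[\phi,\pi]\}, \]
an infinite wedge of angle $\phi$. Its arcs stay in $[\phi,\pi]$, and its law is invariant under reflection in the axis of the wedge, which acts on arcs by $u\mapsto\pi+\phi-u$. We may start it at any stopping time $s$, using the atoms of $\Pi$ after $s$.

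For steps of length one, part~(i) of the next lemma is due to Zerner~\cite{Zerner}. We give a different argument, which also yields part~(ii).

\begin{lemma}
\label{lem:growth}
There are constants $c_0\in(0,1)$ and $T_0\geq1$ such that the following hold.
\begin{itemize}
\item[(i)] For the rancher, $\Pr(\diam K_t<c_0t)\leq\re^{-ct}$ for all $t\geq0$.
\item[(ii)] For the $\phi$-wedge walk with $\phi\in(0,\pi]$, $\Pr(h_t(\phi)\geq c_0\phi t)\geq1/4$ for all $t\geq T_0$.
\end{itemize}
\end{lemma}
\begin{proof}
In case~(i) let $U=\frac{\pi}{3}\Z$ and $H_t=\sum_{i=0}^5h_t(i\pi/3)$. In case~(ii) let $U=\{u_0,\ldots,u_3\}$, where $u_i=\phi+i(\pi-\phi)/3$, and let $H_t=\sum_{i=0}^3h_t(u_i)$. In both cases $H$ is non-negative and non-decreasing, and $I_0$ meets $U$. When $I_t$ contains some $u\in U$, all atoms with $|\psi-u|<\hp$ are accepted, and so $H$ has drift at least $2m$.

Call a maximal time interval on which $I_t\cap U=\emptyset$ an \emph{excursion}. As consecutive arcs intersect, the arcs of an excursion lie between two neighbouring points of $U$, and the arc just before the excursion contains one of these two points, say $u$. During the excursion $Z\cdot\be(u)$ has drift at least $2m\cos(\pi/3)=m$, by~\eqref{eq:drift}. On the other hand, by~\eqref{eq:gap2}, the jumps made from states of the excursion, including the last one, never increase $Z\cdot\be(u)$ by more than $2$ in total.

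Define $\Sigma$ by $\Sigma_0=0$, adding $2$ at each jump made from a state outside the excursions, and subtracting the increment of $Z\cdot\be(u)$ at each jump made from a state of an excursion. Every excursion is preceded by a jump of the first kind, so $\Sigma_t\geq0$. The process $V=H-\frac{m}{4\pi}\Sigma$ has bounded jumps, which occur at rate at most $2\pi$. Its drift is at least $2m-m$ outside the excursions and at least $a:=m^2/(4\pi)$ during them, hence at least $a$ always. So $\exp(-bV_t+3abt/4)$ is a supermartingale for small $b>0$, and since $H\geq V$ and $V_0\geq 0$,
\[ \Pr(H_t\leq at/2)\leq\re^{-ct}. \]
Part~(i) follows because $H_t\leq6\diam K_t$.

For part~(ii), if $\phi<\pi$ and $u\in[\phi,\pi]$, then
\[ \be(u)=\frac{\sin(\pi-u)\,\be(\phi)+\sin(u-\phi)\,\be(\pi)}{\sin(\pi-\phi)}, \]
and both coefficients lie in $[0,\pi/\phi]$. Hence $H_t\leq(4\pi/\phi)(h_t(\phi)+h_t(\pi))$, which is also true for $\phi=\pi$. So for large $t$, with probability at least $1/2$, one of $h_t(\phi)$ and $h_t(\pi)$ exceeds $a\phi t/(16\pi)$. By symmetry they have the same law.
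\end{proof}

\section{Coupling the walks}
\label{sec:coupling}

A \emph{strip walk} is a walk whose arcs all lie in $[0,\pi]$. This is the case if $I_0\subseteq[0,\pi]$ and every hull contains a ray pointing vertically downwards; wedge walks are examples. One should picture the walker moving upwards, with $\be(\alpha_t)$ normal to the edge of the hull on its right and $\be(\beta_t)$ normal to the edge on its left. For a strip walk and $u\in[0,\pi]$, we have $g_t(u)=0$ if and only if $u\in I_t$.

All walks are driven by the same $\Pi$. Write $\Delta Z_t:=Z_t-Z_{t-}$. We first show that ordered arcs give ordered displacements.

\begin{lemma}
\label{lem:disp}
Let $Z,Z'$ be strip walks with $\alpha_{t-}\leq\alpha'_{t-}$ and $\beta_{t-}\leq\beta'_{t-}$. Then
\[ (\Delta Z'_t-\Delta Z_t)\cdot\be(u)\ \begin{cases}\ \geq0&\text{if }\beta'_{t-}\leq u\leq\pi,\\ \ \leq0&\text{if }0\leq u\leq\alpha_{t-}.\end{cases} \]
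\end{lemma}
\begin{proof}
We need only consider an atom $(t,\psi,\lambda)$ accepted by exactly one of the walks. If it is accepted by $Z'$, then $w:=\psi-\hp$ lies in $[\beta_{t-},\beta'_{t-}]$. If it is accepted by $Z$, then $w:=\psi+\hp$ lies in $[\alpha_{t-},\alpha'_{t-}]$. In both cases $\Delta Z'_t-\Delta Z_t=\lambda\be(w+\hp)$, with $w\in[\alpha_{t-},\beta'_{t-}]\subseteq[0,\pi]$. The scalar product with $\be(u)$ is $\lambda\sin(u-w)$, and $|u-w|\leq\pi$.
\end{proof}

Ordered displacements in turn keep the arcs ordered. This is the monotonicity on which the rest of the paper depends.

\begin{proposition}
\label{prop:mono}
Let $Z$ be a strip walk with memory $k\leq\infty$, and suppose that $\alpha_s\leq\phi$. Let $Z'$ be the $\phi$-wedge walk started at time $s$. Then
\[ \alpha_t\leq\alpha'_t\quad\text{and}\quad\beta_t\leq\beta'_t \]
for all $t\geq s$ such that $Z$ makes at most $k$ jumps in $(s,t]$.
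\end{proposition}
\begin{proof}
The inequalities hold at time $s$, since $I'_s=[\phi,\pi]$. Suppose that they hold on $[s,t)$, where $t$ is a jump time of either walk. The restriction on $t$ ensures that both hulls at time $t$ contain all the positions of their walkers since time $s$.

Assume first that $u:=\beta_t>\beta'_t$. Since $\beta'_s=\pi\geq u$, there is a jump time $\sigma\in(s,t]$ with $\beta'_{\sigma-}\geq u$ and $\beta'_r<u$ for all $r\in[\sigma,t]$. By~\eqref{eq:leave}, $u\in I'_{\sigma-}$, and the atom at time $\sigma$ has $\psi<u-\hp$. This atom is accepted by $Z$ as well, because
\[ \alpha_{\sigma-}-\hp\leq\alpha'_{\sigma-}-\hp<\psi<u-\hp\leq\hp\leq\beta_{\sigma-}+\hp . \]
So $\Delta Z_\sigma=\Delta Z'_\sigma$. Applying the first case of Lemma~\ref{lem:disp} at the times in $(\sigma,t]$, and then~\eqref{eq:gap2}, we get
\[ (Z_t-Z_{\sigma-})\cdot\be(u)\leq(Z'_t-Z'_{\sigma-})\cdot\be(u)<0 . \]
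As $Z_{\sigma-}\in K_t$, this contradicts $u\in I_t$.

Assume next that $u:=\alpha'_t<\alpha_t$. Since $\alpha_s\leq\phi\leq u$, there is a jump time $\sigma\in(s,t]$ with $\alpha_{\sigma-}\leq u$ and $\alpha_r>u$ for all $r\in[\sigma,t]$. By~\eqref{eq:leave}, $u\in I_{\sigma-}$, and the atom at time $\sigma$ has $\psi>u+\hp$. It is accepted by $Z'$ as well, because
\[ \alpha'_{\sigma-}-\hp\leq\hp\leq u+\hp<\psi<\beta_{\sigma-}+\hp\leq\beta'_{\sigma-}+\hp . \]
The second case of Lemma~\ref{lem:disp} and~\eqref{eq:gap2} give
\[ (Z'_t-Z'_{\sigma-})\cdot\be(u)\leq(Z_t-Z_{\sigma-})\cdot\be(u)<0 , \]
which contradicts $u\in I'_t$.
\end{proof}

\section{Renewal structure}
\label{sec:renewal}

The aim of this section is to show that a strip walk which has once had $\alpha\leq\phi$ does so again and again, at intervals that are polynomial in $1/\phi$. We argue by induction, decreasing $\phi$ by a fixed factor at each stage. The mechanism is that a $\phi$-wedge walk pushes back its right-hand wall at a rate of order $\phi$, by Lemma~\ref{lem:growth}(ii), and this is enough to carry it beyond a slightly steeper wall.

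Call a pair $(\phi,T)$, with $\phi\in(0,\pi]$, \emph{good} if $T\geq\max(T_0,1/\phi)$ and the $\phi$-wedge walk satisfies
\[ \Exp\exp(\tau/T)\leq10,\qquad\text{where }\tau:=\inf\{t\geq T:\alpha_t=\phi\}. \]
Given a good pair, set $\tau_0=0$. For $i\geq1$, let $Z^{(i)}$ be the $\phi$-wedge walk started at time $\tau_{i-1}$, and let $\tau_i$ be the first time $t\geq\tau_{i-1}+T$ with $\alpha^{(i)}_t=\phi$. We call $(\tau_{i-1},\tau_i]$ the $i$th \emph{cycle}. The cycles, with their walks, are i.i.d.

For a time interval $J$, let $Q(J)$ count the atoms with time in $J$ and $\psi\in(-\hp,\frac{3\pi}{2})$. This is a Poisson process of rate $2\pi$ which includes all the jumps of every strip walk. When a memory $k$ is given, a cycle $J$ is \emph{overfull} if $Q(J)>k$.

Let $Z$ be a strip walk with memory $k$ and $\alpha_0\leq\phi$. Proposition~\ref{prop:mono}, applied to one cycle after another, shows that if none of the first $j$ cycles is overfull, then for $1\leq i\leq j$,
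\begin{equation}
\label{eq:cycles}
\alpha_t\leq\alpha^{(i)}_t\text{ and }\beta_t\leq\beta^{(i)}_t\text{ for }t\in[\tau_{i-1},\tau_i];\quad\text{in particular, }\alpha_{\tau_i}\leq\phi .
\end{equation}
Set $\delta:=c_0/400$ and $c_1:=c_0/20$.

\begin{lemma}
\label{lem:descent}
For each good pair $(\phi,T)$ and each $j\in\N$, there is an event $E_j$, determined by $\Pi$ and with $\Pr(E_j)\geq1-C\re^{-cj}$, on which $\tau_j\leq3Tj$ and the following holds. Let $Z$ be a strip walk with $\alpha_0\leq\phi$ for which none of the first $j$ cycles is overfull. If
\[ r\in[0,\tau_1],\qquad(1-\delta)\phi\leq\theta\leq\phi,\qquad g_r(\theta)\leq c_1\phi Tj, \]
then $\alpha_t\leq\theta$ for some $t\in[r,\tau_j]$.
\end{lemma}
\begin{proof}
Let $\hat Z$ be the process whose increments in the $i$th cycle are those of $Z^{(i)}$, and put $\zeta_i=(\hat Z_{\tau_i}-\hat Z_{\tau_{i-1}})\cdot\be(\phi)$. At time $\tau_i$, the process $Z^{(i)}\cdot\be(\phi)$ is at its running maximum. Hence $\zeta_i\geq0$, and $\Pr(\zeta_i\geq c_0\phi T)\geq1/4$ by Lemma~\ref{lem:growth}(ii). Define
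\[ E_j:=\bigl\{\tau_j\leq3Tj,\quad Q((0,3Tj])\leq20Tj,\quad\zeta_2+\cdots+\zeta_j\geq c_0\phi Tj/10\bigr\}. \]
The first condition fails with probability at most $(10\re^{-3})^j$, and $10\re^{-3}<1$. The other two fail with probability at most $C\re^{-cj}$, by Poisson and binomial tail bounds.

Suppose that $E_j$ occurs. We have $(\hat Z_{\tau_1}-\hat Z_r)\cdot\be(\phi)\geq0$ and $\|\be(\theta)-\be(\phi)\|\leq\delta\phi$, so
\[ (\hat Z_{\tau_j}-\hat Z_r)\cdot\be(\theta)\geq\zeta_2+\cdots+\zeta_j-20\delta\phi Tj\geq c_1\phi Tj\geq g_r(\theta). \]
If $\alpha_t>\theta$ throughout $[r,\tau_j]$, then~\eqref{eq:cycles} and the second case of Lemma~\ref{lem:disp} give $(Z_{\tau_j}-Z_r)\cdot\be(\theta)\geq(\hat Z_{\tau_j}-\hat Z_r)\cdot\be(\theta)$. This contradicts~\eqref{eq:gap}.
\end{proof}

We can now carry out the induction.

\begin{lemma}
\label{lem:good}
There is a constant $\kappa\geq1$ such that for every $\phi\in(0,\pi]$, some pair $(\phi,T)$ with $T\leq C\phi^{-\kappa}$ is good.
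\end{lemma}
\begin{proof}
The $\pi$-wedge walk has $\alpha_t=\pi$ for all $t$, so $(\pi,T_0)$ is good. We will find an integer $M\geq2$ such that, if $(\phi,T)$ is good and $(1-\delta)\phi\leq\theta\leq\phi$, then $(\theta,MT)$ is good. The lemma then follows with $\kappa=\log M/\log\frac{1}{1-\delta}$.

Certainly $MT\geq\max(T_0,1/\theta)$. Let $Z$ be the $\theta$-wedge walk, and let $\tau'$ be the first time $t\geq MT$ with $\alpha_t=\theta$. Form the cycles of $(\phi,T)$; by~\eqref{eq:cycles}, $\alpha_{\tau_i}\leq\phi$ for all $i$. If $\tau'>MT$, there is a jump time $r\leq MT$ with $\alpha_{r-}=\theta$ and $\alpha_t>\theta$ for all $t\in[r,\tau')$. By~\eqref{eq:gap2}, $g_r(\theta)\leq1\leq\phi T$. Since $\tau_M\geq MT$, we have $r\in[\tau_{i-1},\tau_i]$ for some $i\leq M$.

Take $j\geq1/c_1$, and suppose that the $M$ copies of $E_j$ obtained by shifting time to $\tau_0,\ldots,\tau_{M-1}$ all occur. Then Lemma~\ref{lem:descent}, applied from time $\tau_{i-1}$, gives $\tau'\leq\tau_{i-1}+3Tj\leq MT+3Tj$. So for all $j\in\N$,
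\[ \Pr\Bigl(\frac{\tau'}{MT}>1+\frac{3j}{M}\Bigr)\leq CM\re^{-cj}. \]
It follows that $\Exp\exp(\tau'/(MT))\to\re$ as $M\to\infty$, uniformly in $\phi$, $T$ and $\theta$. We fix $M$ so large that this expectation is at most $10$.
\end{proof}

The next proposition records what we will use from this section. When $k=\infty$, the terms containing $k$ are absent.

\begin{proposition}
\label{prop:return}
There is a constant $C_1$ such that the following hold for every $\phi\in(0,\pi]$ and every strip walk with memory $k\leq\infty$ and a fixed initial state with $\alpha_0\leq\phi$.
\begin{itemize}
\item[(i)] For all $t,L\geq0$,
\[ \Pr(\alpha_r>\phi\text{ for all }r\in[t,t+L])\leq C\re^{-c\phi^\kappa L}+C(1+t+L)\re^{-c\phi^\kappa k}. \]
\item[(ii)] If $(1-\delta)\phi\leq\theta\leq\phi$ and $L\geq C_1g_0(\theta)/\phi$, then
\[ \Pr(\alpha_r>\theta\text{ for all }r\in[0,L])\leq C\re^{-c\phi^\kappa L}+C(1+L)\re^{-c\phi^\kappa k}. \]
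\end{itemize}
\end{proposition}
\begin{proof}
Take $T$ from Lemma~\ref{lem:good}. A given cycle is overfull with probability at most
\[ \Pr(\tau_1>k/7)+\Pr\bigl(Q((0,k/7])>k\bigr)\leq10\re^{-k/(7T)}+\re^{-ck}, \]
and at most $1+t+L$ cycles begin by time $t+L$. This accounts for the terms containing $k$, and we may suppose that none of these cycles is overfull.

By~\eqref{eq:cycles}, the event in~(i) then implies that $\tau_{i-1}<t$ and $\tau_i>t+L$ for some $i$. Condition on $\calF_{\tau_{i-1}}$ and recall that the $\tau_i$ are at least $T$ apart. The probability is thus at most
\[ \Exp\sum_{i:\,\tau_{i-1}<t}10\,\re^{-(t+L-\tau_{i-1})/T}\leq10\,\re^{-L/T}\sum_{l\geq0}\re^{-l}, \]
which proves~(i). In~(ii) we may assume that $L\geq3T$, since otherwise the bound is trivial. Let $j=\lfloor L/(3T)\rfloor\geq L/(6T)$. With $C_1=6/c_1$ we have $g_0(\theta)\leq c_1\phi Tj$, and Lemma~\ref{lem:descent} applies with $r=0$.
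\end{proof}

The law of $\Pi$ is invariant under translations and reflections of the coordinate $\psi$, and $\Pi$ has the strong Markov property. So we may apply Proposition~\ref{prop:return} conditionally on $\calF_s$, for a stopping time $s$, and after any $\calF_s$-measurable rotation or reflection of the plane. In particular, it has a mirror image concerning $\beta$.

\section{The limiting direction}
\label{sec:direction}

In this section and the next, $Z$ is the rancher unless we say otherwise. Its hull is bounded, so it is not a strip walk. We begin with two devices for comparing it with one.

First, let $s$ be a stopping time and let $F$ be an $\calF_s$-measurable real number such that $I_s$ meets $(F,F+\pi)$. Replace $K_s$ by $K_s+\{x\be(F-\hp):x\geq0\}$. This changes the arc to $I_s\cap[F,F+\pi]$, and does not change the gaps in directions $u\in[F,F+\pi]$. Let $\tilde Z$ be the walk with full memory started from this state at time $s$. After a rotation by $-F$ it is a strip walk, and we call it the \emph{strip version} of $Z$ from time $s$ in the frame $F$. By~\eqref{eq:accept} and induction on the jumps,
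\begin{equation}
\label{eq:strip}
\begin{gathered}
\tilde Z_t=Z_t\text{ and }\tilde I_t=I_t\cap[F,F+\pi]\\
\text{until $Z$ first accepts an atom with }\psi\notin(F-\hp,F+\tfrac{3\pi}{2}).
\end{gathered}
\end{equation}

Second, let $o_s$ be a point of $K_s$ farthest from $Z_s$, and put $\rho_s:=\|Z_s-o_s\|\geq\frac12\diam K_s$. At any time $t\geq s$, every outer normal has non-negative scalar product with $Z_t-o_s$. So $Z_s-o_s$ has a unique argument $\Theta_s\in\R$ with $I_s\subseteq[\Theta_s-\hp,\Theta_s+\hp]$. As long as $N_t-N_s\leq\rho_s/2$, let $\Theta_{s,t}$ be the argument of $Z_t-o_s$ within $\pi/6$ of $\Theta_s$. Since consecutive arcs intersect, for such times $r,t$ we have
\begin{equation}
\label{eq:far}
I_t\subseteq[\Theta_{s,t}-\hp,\Theta_{s,t}+\hp],\qquad|\Theta_{s,t}-\Theta_{s,r}|\leq C|N_t-N_r|/\rho_s .
\end{equation}

For real $n\geq1$, let $R_n$ be the event that $\diam K_n\geq c_0n$, that $N_{2n}\leq14n$, and that
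\[ N_t-N_s\leq7(t-s)+n^{1/4}\quad\text{whenever }n\leq s\leq t\leq2n. \]
By Lemma~\ref{lem:growth}(i) and Poisson tail bounds, $\Pr(R_n)\geq1-\exp(-n^c)$ for large $n$.

Say that a pair $(A,B)$ of real numbers is \emph{seen} in a time interval $J$ if $\alpha_r\leq A$ and $\beta_{r'}\geq B$ for some $r,r'\in J$. Its \emph{angle} is $\pi-(B-A)$. If a pair with small angle is seen in a short time interval, then the hull is thin. The next lemma shows that the angle can be reduced by a constant factor in time of order $n$. Fix
\[ \eta:=c_0/250,\qquad\delta_1:=\min\{\delta/2,\ \eta/(60C_1)\}. \]

\begin{lemma}
\label{lem:epoch}
Let $n$ be large, and put $\eps=n^{-1/(8\kappa)}$, $L=n^{1/4}$ and $n'=(1+\eta)n$. Given $\calF_n$-measurable $A\leq B$, define
\begin{align*}
p&=(A+\eps)-(\Theta_n-\hp), & A'&=A+\eps-\delta_1p,\\
q&=(\Theta_n+\hp)-(B-\eps), & B'&=B-\eps+\delta_1q .
\end{align*}
There is an event contained in $R_n$, of probability at least $1-\exp(-n^c)$, on which the following holds. If $(A,B)$ is seen in $[n,n+L]$, then $p,q>0$, the pair $(A+\eps,B-\eps)$ is seen in $[t,t+L]$ for every $t\in[n,n']$, and $(A',B')$ is seen in $[n',n'+L]$.
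\end{lemma}
\begin{proof}
We work on $R_n$, and assume that $(A,B)$ is seen in $[n,n+L]$. Put $n''=(1+2\eta)n$. By the choice of $\eta$ we have $N_{n''}-N_n\leq\rho_n/8$, so~\eqref{eq:far} applies with $s=n$ throughout $[n,n'']$. Over $O(L)$ jumps, $\Theta_{n,t}$ changes by $O(L/n)=o(\eps)$. It follows that $p,q\geq\eps/2$; also $p+q\leq\pi+2\eps$. By symmetry it suffices to prove the assertions about $\alpha$. Set
\[ \phi=p/2\in[\eps/4,2],\qquad F=\Theta_n-\hp+\phi,\qquad A^+=A+\eps . \]
Then $A^+=F+\phi$ and $A'=F+(1-2\delta_1)\phi$. All these quantities are $\calF_n$-measurable, and all strip versions below are taken in the frame $F$.

Let $\calS$ consist of $n$ and the first $\lfloor14n\rfloor$ jump times after $n$. We impose two conditions on the strip version from each $s\in\calS$.
\begin{itemize}
\item[(a)] If $a\in\{A^+,A'\}$ and $a\in I_s$, then every subinterval of $[s,s+n]$ of length $L$ contains a time at which $\tilde\alpha\leq a$.
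\item[(b)] If $A'<\alpha_s\leq A^+$ and $\diam K_s\leq15n$, then $\tilde\alpha\leq A'$ at some time in $[s,s+\eta n/2]$.
\end{itemize}
For~(a), apply Proposition~\ref{prop:return}(i), with angle $a-F\geq\eps/8$, to the intervals $[s+i,s+i+L-1]$ for integers $0\leq i\leq n$. For~(b), note that
\[ g_s(A')\leq(\alpha_s-A')\diam K_s\leq30\delta_1\phi n\leq\frac{\phi}{C_1}\cdot\frac{\eta n}{2}, \]
and apply Proposition~\ref{prop:return}(ii). So on the $\calF_n$-measurable event $\{\eps/4\leq\phi\leq2\}$, these conditions all hold except with probability at most $Cn^2\exp(-cn^{1/8})$. We assume that they hold. The rest of the proof is deterministic.

We first claim that for $r\in[n,n'']$,
\begin{equation}
\label{eq:theta}
\alpha_r\leq A^+\quad\Longrightarrow\quad\Theta_{n,r}\leq\Theta_n+\phi/2 .
\end{equation}
We may suppose that $\Theta_{n,r}\geq\Theta_n$, and then $0\leq\alpha_r-(\Theta_n-\hp)\leq2\phi$ by~\eqref{eq:far}. Since $(Z_r-Z_n)\cdot\be(\alpha_r)\geq0$, we obtain
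\[ (Z_r-o_n)\cdot\be(\Theta_n+\hp)=(Z_r-Z_n)\cdot\be(\Theta_n+\hp)\leq2\phi\|Z_r-Z_n\|\leq\phi\rho_n/4 . \]
Also $(Z_r-o_n)\cdot\be(\Theta_n)\geq\rho_n/2$. Hence $\tan(\Theta_{n,r}-\Theta_n)\leq\phi/2$, which proves~\eqref{eq:theta}. Combining~\eqref{eq:theta} with~\eqref{eq:far}, we see that for $t\leq n''$,
\begin{equation}
\label{eq:beta}
\begin{gathered}
\beta_t\leq\Theta_n+\hp+\phi=F+\pi\\
\text{if }\alpha_r\leq A^+\text{ for some }r\in[n,t]\text{ with }N_t-N_r\leq9L .
\end{gathered}
\end{equation}

Next let $a\in\{A^+,A'\}$. Suppose that $\sigma>n$ is a jump time with $\alpha_{\sigma-}\leq a$, and that $\alpha_t>a$ throughout $[\sigma,\sigma+L]\subseteq[n,n'']$. Let $s$ be the last element of $\calS$ before $\sigma$. By~\eqref{eq:leave}, $a\in I_s$, and the jump at $\sigma$ has $\psi>a+\hp$. The jumps in $(\sigma,\sigma+L]$ have $\psi>a-\hp>F-\hp$. By~\eqref{eq:beta} with $r=s$, all these jumps have $\psi<F+\frac{3\pi}{2}$. So by~\eqref{eq:strip}, $Z$ agrees with its strip version from $s$ up to time $\sigma+L$, and this contradicts~(a). We conclude that
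\begin{equation}
\label{eq:persist}
\begin{gathered}
\text{if }\alpha_r\leq a\text{ for some }r\geq n,\text{ then every subinterval of }[r,n'']\\
\text{of length $L$ contains a time at which }\alpha\leq a .
\end{gathered}
\end{equation}

Now let $s$ be the first time from $n$ onwards with $\alpha_s\leq A^+$. Then $s\in\calS$ and $s\leq n+L$. By~\eqref{eq:persist} with $a=A^+$, each interval $[t,t+L]$ with $t\in[n,n']$ contains a time at which $\alpha\leq A^+$, as required. With~\eqref{eq:beta}, it also follows that $\beta_t\leq F+\pi$ throughout $[s,n'']$. If $\alpha_t>A'$ held throughout $[s,s+\eta n/2]$, then $Z$ would agree there with its strip version from $s$, contrary to~(b). So $\alpha\leq A'$ at some time in $[n,n']$, and~\eqref{eq:persist} with $a=A'$ completes the proof.
\end{proof}

Iterating the lemma gives the limiting direction. Let $\Theta:=\lim_{t\to\infty}\Theta_t$ if this limit exists, and $\Theta:=0$ otherwise.

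\begin{proposition}
\label{prop:thin}
There is a constant $\gamma_1>0$ such that, for large $n$, with probability at least $1-\exp(-n^c)$ the following holds for all $t\geq n$. The pair
\[ \bigl(\Theta-\hp+t^{-\gamma_1},\ \Theta+\hp-t^{-\gamma_1}\bigr) \]
is seen in $[t,t+t^{1/4}]$, and
\[ |\Theta_t-\Theta|\leq t^{-\gamma_1},\qquad|Z_t\cdot\be(\Theta+\hp)|\leq t^{1-\gamma_1}. \]
\end{proposition}
\begin{proof}
Let $n_j=(1+\eta)^j\sqrt n$ and $\eps_j=n_j^{-1/(8\kappa)}$. Set $A_0=B_0=\alpha_{n_0}$, and obtain $(A_{j+1},B_{j+1})$ from $(A_j,B_j)$ by the formulas of Lemma~\ref{lem:epoch} at time $n_j$. The angles $\Phi_j$ of these pairs are deterministic:
\[ \Phi_0=\pi,\qquad\Phi_{j+1}=(1-\delta_1)(\Phi_j+2\eps_j). \]
For large $n$ we have $0<\Phi_j\leq\pi$, so $A_j\leq B_j$ as the lemma requires. Choose $b\in(0,1/(16\kappa))$ with $(1+\eta)^{-2b}>1-\delta_1$. Then $\Phi_j+\eps_j\leq C(n_0/n_j)^{2b}$, which is at most $Cn_j^{-b}$ when $n_j\geq n/2$.

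With probability at least $1-\exp(-n^c)$, the events of Lemma~\ref{lem:epoch} occur for every $j$; suppose that they do. By induction, $(A_j,B_j)$ is seen in $[n_j,n_j+n_j^{1/4}]$ for all $j$. At stage $j$ we have $0<p<\Phi_j+2\eps_j$, so $|A_{j+1}-A_j|\leq\Phi_j+3\eps_j$. Hence there is a real number $\Theta^*$ such that, when $n_j\geq n/2$, the numbers $A_j$ and $B_j$ lie within $Cn_j^{-b}$ of $\Theta^*-\hp$ and $\Theta^*+\hp$ respectively. By the lemma again, for each $t\geq n$ there are $r,r'\in[t,t+t^{1/4}]$ with
\[ \alpha_r\leq\Theta^*-\hp+Ct^{-b},\qquad\beta_{r'}\geq\Theta^*+\hp-Ct^{-b}. \]
On the other hand, \eqref{eq:far} with $s=t$ and the events $R_{n_j}$ show that
\[ \alpha_r\geq\Theta_t-\hp-Ct^{-3/4},\qquad\beta_{r'}\leq\Theta_t+\hp+Ct^{-3/4}. \]
Together these give $|\Theta_t-\Theta^*|\leq Ct^{-b}$, so that $\Theta^*=\Theta$. They also show that $\alpha_r$ and $\beta_{r'}$ lie within $Ct^{-b}$ of $\Theta-\hp$ and $\Theta+\hp$ respectively.

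Finally, the hull contains the origin, so $Z_r\cdot\be(\alpha_r)\geq0$ and $Z_{r'}\cdot\be(\beta_{r'})\geq0$. Since $\|Z_t\|\leq Ct$, and $Z_r$ and $Z_{r'}$ are within $Ct^{1/4}$ of $Z_t$, we get $|Z_t\cdot\be(\Theta+\hp)|\leq Ct^{1-b}$. The result follows with $\gamma_1=b/2$.
\end{proof}

\section{The limiting speed}
\label{sec:speed}

By~\eqref{eq:drift}, the vertical drift and the jump rate of a strip walk are $f_1(\alpha_t,\beta_t)$ and $f_2(\alpha_t,\beta_t)$, where
\[ f_1(\alpha,\beta):=m(\sin\alpha+\sin\beta),\qquad f_2(\alpha,\beta):=\pi+\beta-\alpha . \]
We show that time averages of such functions hardly depend on the initial hull, provided that the walk soon touches both sides of it. The reason is that the walk is then sandwiched between two wedge walks whose laws differ by a small rotation. For a strip walk, let $S_\phi$ be the first time by which the pair $(\phi,\pi-\phi)$ has been seen.

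\begin{lemma}
\label{lem:average}
For each Lipschitz function $f:\R^2\to\R$, there are constants $\bar f$ and $C_f$ such that, for every strip walk with memory $k\leq\infty$, every $\phi\in(0,\pi]$ and every $T\geq1$,
\[ \Bigl|\frac1T\Exp\int_0^Tf(\alpha_t,\beta_t)\,\ud t-\bar f\Bigr|\leq C_f\Bigl(\phi+\frac{\phi^{-\kappa}+\Exp[S_\phi\wedge T]}{T}+\Pr\bigl(Q((0,T])>k\bigr)\Bigr). \]
\end{lemma}
\begin{proof}
Adding a multiple of $\alpha+\beta$ to $f$ makes it non-decreasing in both arguments, so by linearity we may assume that it has this property. Let $a(\phi,T)$ be the value of $T^{-1}\Exp\int_0^Tf(\alpha_t,\beta_t)\,\ud t$ for the $\phi$-wedge walk. We first show that for any strip walk,
\begin{equation}
\label{eq:sandwich}
\Bigl|\frac1T\Exp\int_0^Tf(\alpha_t,\beta_t)\,\ud t-a(\phi,T)\Bigr|\leq C_f\Bigl(\phi+\frac{\Exp[S_\phi\wedge T]}{T}+\Pr\bigl(Q((0,T])>k\bigr)\Bigr).
\end{equation}

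Let $\sigma\leq S_\phi$ be the first time at which $\alpha\leq\phi$. Since $f$ is bounded on $[0,\pi]^2$, the event $\{\sigma>T\}$ contributes at most $C_f\Exp[S_\phi\wedge T]/T$. On $\{\sigma\leq T\}$, replacing $\int_0^T$ by $\int_\sigma^{\sigma+T}$ costs at most $C_f\sigma$. Unless $Q((\sigma,\sigma+T])>k$, Proposition~\ref{prop:mono} bounds the new integral from above by that of the $\phi$-wedge walk started at time $\sigma$. This proves the upper bound in~\eqref{eq:sandwich}.

For the lower bound, start at the first time at which $\beta\geq\pi-\phi$. The mirror image of Proposition~\ref{prop:mono} bounds both ends of the arc from below by those of a walk started from the tip of the wedge with arc $[0,\pi-\phi]$. The arcs of this walk are distributed as those of the $\phi$-wedge walk, translated by $-\phi$. As $f$ is Lipschitz, \eqref{eq:sandwich} follows.

Now apply~\eqref{eq:sandwich} to the $0$-wedge walk on each interval $[iT,(i+1)T]$. By Proposition~\ref{prop:return}(i) and its mirror image, the expected time from $iT$ until $(\phi,\pi-\phi)$ has been seen is at most $C\phi^{-\kappa}$, uniformly in $i$. So for this walk, every limit point of $t^{-1}\Exp\int_0^tf(\alpha_r,\beta_r)\,\ud r$, as $t\to\infty$, lies within $C_f(\phi+\phi^{-\kappa}/T)$ of $a(\phi,T)$. Letting $T\to\infty$ and then $\phi\to0$ shows that there is only one limit point, which we call $\bar f$. Thus $|a(\phi,T)-\bar f|\leq C_f(\phi+\phi^{-\kappa}/T)$, and the lemma follows from~\eqref{eq:sandwich}.
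\end{proof}

The proof identifies $\bar f$ as a long-run average for the $0$-wedge walk $Z^0$, whose initial hull is a ray. In particular $\bar f_1\geq0$ and $\bar f_2\geq\pi$. Writing $N^0$ for the jump count of $Z^0$, we define
\begin{equation}
\label{eq:v}
v:=\frac{\bar f_1}{\bar f_2}=\lim_{t\to\infty}\frac{\Exp[Z^0_t\cdot\be(\hp)]}{\Exp N^0_t}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $n$ be a large power of $2$, and divide $[n,2n]$ into $\lceil n^{2/3}\rceil$ windows of equal length $T$, so that $T\sim n^{1/3}$. For a window $[s,s+T]$, put
\[ D_s:=(Z_{s+T}-Z_s)\cdot\be(\Theta_s). \]
Let $\tilde Z$ be the strip version from $s$ in the frame $F=\Theta_s-\hp$, and define $\tilde D_s$ from $\tilde Z$ in the same way.

By~\eqref{eq:strip} and~\eqref{eq:far}, as long as $Z$ and $\tilde Z$ have agreed, they separate at time $t$ at rate at most $C(N_t-N_s)/\rho_s$. (When $N_t-N_s>\rho_s/2$ this holds simply because the jump rate is at most $2\pi$.) By Lemma~\ref{lem:growth}(i), $\rho_s\geq c_0n/2$ except with probability $\re^{-cn}$. Hence the walks separate during the window with probability at most $CT^2/n\leq Cn^{-1/3}$. The second moments of $D_s$ and $\tilde D_s$ are at most $CT^2$, so by the Cauchy--Schwarz inequality,
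\[ \Exp|D_s-\tilde D_s|\leq CTn^{-1/6}. \]

Take $\phi=n^{-\gamma_2}$, where $\gamma_2=\min\{\gamma_1/2,1/(8\kappa)\}$. If the event in Proposition~\ref{prop:thin} occurs and the two walks do not separate, then $\tilde Z$ sees $(F+\phi,F+\pi-\phi)$ by time $s+s^{1/4}$. So the time $S_\phi$ for the rotated strip version satisfies $\Exp[S_\phi\wedge T]\leq Cn^{1/4}$. Apply Lemma~\ref{lem:average} to this walk, conditionally on $\calF_s$, with $f=f_1$ and $k=\infty$. With $\gamma_3=\min\{\gamma_2,1/12\}$, we obtain
\[ \Exp\bigl|\Exp[D_s\mid\calF_s]-T\bar f_1\bigr|\leq CTn^{-\gamma_3}. \]
The variables $D_s-\Exp[D_s\mid\calF_s]$, over successive windows, are martingale differences with second moments at most $CT^2$. By Doob's inequality,
\[ \Exp\max_{j\leq\lceil n^{2/3}\rceil}\Bigl|\sum_{i=0}^{j-1}(D_{n+iT}-T\bar f_1)\Bigr|\leq Cn^{1-\gamma_3}+CTn^{1/3}\leq Cn^{1-\gamma_3}. \]
By Markov's inequality and the Borel--Cantelli lemma, a.s.\ the maximum is at most $n^{1-\gamma_3/2}$ for all large powers $n$ of $2$. The same argument applies with $N_{s+T}-N_s$ in place of $D_s$ and $f_2$ in place of $f_1$.

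Almost surely, $R_n$ occurs for all large powers $n$ of $2$, and the conclusions of Proposition~\ref{prop:thin} hold for all large $t$. Then each window contains at most $8T$ jumps, and replacing $\be(\Theta_s)$ by $\ell:=\be(\Theta)$ in all the $D_s$ changes their partial sums by $O(n^{1-\gamma_1})$. Sum over the dyadic intervals, and use Proposition~\ref{prop:thin} for the component orthogonal to $\ell$. With $\gamma=\gamma_3/2$, we find that a.s.,
\[ Z_t=\bar f_1t\,\ell+O(t^{1-\gamma}),\qquad N_t=\bar f_2t+O(t^{1-\gamma}). \]
If $\bar f_1$ were zero, we would have $\diam K_t=o(t)$ a.s., contrary to Lemma~\ref{lem:growth}(i). So $v>0$. Since $Z_t=X_{1+N_t}$, it follows that $X_n=vn\ell+O(n^{1-\gamma})$ a.s. Bounded convergence gives $\Exp\|X_n\|/n\to v$. Lastly, $\ell=\lim_{n\to\infty}X_n/\|X_n\|$ is uniform on the circle because the law of $X$ is invariant under rotations.
\end{proof}

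\section{The planar case with long memory}
\label{sec:memory}

Throughout this section $\mu(\ud\lambda)=2\lambda\,\ud\lambda$. We use the following description of $v_{2,k}$ from~\cite{CMW}. For a fixed unit vector $\ell$, the \emph{homogeneous process} $X^\ell$ of~\cite[\S4]{CMW} has steps uniform on the disc, and for $n>k$ it avoids the set
\[ \conv\{X^\ell_{n-k},\ldots,X^\ell_n\}+\{-x\ell:x\geq0\}. \]
By~\cite[Proposition~4.4]{CMW}, its trajectory splits into i.i.d.\ pieces whose displacements have mean $u_{2,k}\ell$ and whose numbers of steps have finite mean $k\lambda_{2,k}$. The proof of~\cite[Theorem~1.1]{CMW} shows that $v_{2,k}=u_{2,k}/(k\lambda_{2,k})$. By the strong law of large numbers, therefore,
\begin{equation}
\label{eq:cmw}
X^\ell_n/n\to v_{2,k}\ell,\quad\text{a.s.}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:memory}]
We may assume that $k$ is large. Take $\ell=\be(\hp)$, and let $Z$ be the homogeneous process, from its $(k+1)$th step onwards, run in continuous time. This is a strip walk with memory $k$. Its remembered positions lie within distance $k$ of $Z_t$, so
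\begin{equation}
\label{eq:kgap}
g_t(\theta)\leq k(\alpha_t-\theta)\quad\text{for }0\leq\theta\leq\alpha_t .
\end{equation}
Let $\phi_j=(1-\delta)^j\pi$. Let $J$ be the largest integer with $\phi_J\geq k^{-1/(4\kappa)}$, and put $\phi=\phi_J$. Then $J\leq C\log k$ and $\phi\leq2k^{-1/(4\kappa)}$.

Suppose that $\alpha\leq\phi_j$ at some stopping time, where $j<J$. By~\eqref{eq:kgap} and Proposition~\ref{prop:return}(ii), we have $\alpha\leq\phi_{j+1}$ within a further time $C_1k$, except with probability $Ck\exp(-ck^{3/4})$. The condition $\alpha\leq\phi_0$ always holds. So from any state we reach $\alpha\leq\phi$ within time $C_1kJ\leq k^2$, except with probability $Ck^2\exp(-ck^{3/4})$.

Now fix $s\geq k^2$. Start this descent at time $s-k^2$, and when it is complete apply Proposition~\ref{prop:return}(i) with $L=k^{1/3}$. Arguing in the same way for $\beta$, we find that $(\phi,\pi-\phi)$ is seen in $[s,s+k^{1/3}]$ except with probability $C\exp(-ck^{1/12})$. Lemma~\ref{lem:average}, applied from time $s$ with $T=k^{1/2}$, then gives
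\[ \Bigl|\frac1T\Exp\int_s^{s+T}f_i(\alpha_t,\beta_t)\,\ud t-\bar f_i\Bigr|\leq Ck^{-\gamma},\qquad i=1,2, \]
with $\gamma=\min\{1/(4\kappa),1/6\}$, uniformly in $s\geq k^2$. Consequently, as $t\to\infty$, all limit points of $t^{-1}\Exp[(Z_t-Z_0)\cdot\ell]$ and $t^{-1}\Exp N_t$ lie within $Ck^{-\gamma}$ of $\bar f_1$ and $\bar f_2$ respectively.

By~\eqref{eq:cmw}, $t^{-1}\bigl((Z_t-Z_0)\cdot\ell-v_{2,k}N_t\bigr)\to0$ a.s. These variables are bounded in absolute value by $2N_t/t$, which is bounded in $L^2$ for $t\geq1$, so their means also tend to zero. Hence $|\bar f_1-v_{2,k}\bar f_2|\leq Ck^{-\gamma}$. Since $\bar f_2\geq\pi$, and $v_{2,\infty}=\bar f_1/\bar f_2$ by~\eqref{eq:v}, the theorem follows.
\end{proof}

\begin{thebibliography}{9}

\bibitem{ABV03} O.~Angel, I.~Benjamini and B.~Vir\'ag, Random walks that avoid their past convex hull. \emph{Electron.\ Commun.\ Probab.} \textbf{8} (2003) 6--16.

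\bibitem{BFV10} V.~Beffara, S.~Friedli and Y.~Velenik, Scaling limit of the prudent walk. \emph{Electron.\ Commun.\ Probab.} \textbf{15} (2010) 44--58.

\bibitem{BW03} I.~Benjamini and D.B.~Wilson, Excited random walk. \emph{Electron.\ Commun.\ Probab.} \textbf{8} (2003) 86--92.

\bibitem{BR07} J.~B\'erard and A.~Ram\'{\i}rez, Central limit theorem for the excited random walk in dimension $d\geq2$. \emph{Electron.\ Commun.\ Probab.} \textbf{12} (2007) 303--314.

\bibitem{CMVW} F.~Comets, M.V.~Menshikov, S.~Volkov and A.R.~Wade, Random walk with barycentric self-interaction. \emph{J.\ Stat.\ Phys.} \textbf{143} (2011) 855--888.

\bibitem{CMW} F.~Comets, M.V.~Menshikov and A.R.~Wade, Random walks avoiding their convex hull with a finite memory. \emph{Indag.\ Math.} \textbf{31} (2020) 117--146; arXiv:1902.09812.

\bibitem{Lig} T.M.~Liggett, \emph{Interacting Particle Systems}. Springer, New York, 1985.

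\bibitem{Pem} R.~Pemantle, A survey of random processes with reinforcement. \emph{Probab.\ Surv.} \textbf{4} (2007) 1--79.

\bibitem{Zerner} M.P.W.~Zerner, On the speed of a planar random walk avoiding its past convex hull. \emph{Ann.\ Inst.\ H.\ Poincar\'e Probab.\ Statist.} \textbf{41} (2005) 887--900.

\end{thebibliography}

\end{document}
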